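\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbf{R}}}
\newcommand\x{{\mathbf{x}}}
\newcommand\bb{{\mathbf{b}}}
\newcommand\LL{{\mathcal{L}}}
\newcommand\A{{\mathcal{A}}}
\newcommand\D{{\mathcal{D}}}
\newcommand\N{{\mathcal{N}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering near the Zakharov-Kuznetsov soliton]{Scattering near the soliton for the three-dimensional Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove full asymptotic stability of the soliton for the Zakharov-Kuznetsov equation
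$$ u_t + (\Delta u + u^2)_x = 0 $$
on $\R^3$. If the perturbation is small in $H^1 \cap \dot H^{-1/2-\sigma}$ and in $\langle \x\rangle^{-\sigma} L^2$ for some $\sigma>0$, then the solution is the sum of a soliton, a free wave, and an error which decays at a polynomial rate in $H^1(\R^3)$. No symmetry is assumed. This strengthens the local asymptotic stability theorem of Farah, Holmer, Roudenko and Yang \cite{fhry}.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behaviour of real solutions of the Zakharov-Kuznetsov (ZK) equation
\begin{equation}\label{zk}
u_t + (\Delta u + u^2)_x = 0; \quad u(0) = u_0 \in H^1(\R^3),
\end{equation}
where $\x = (x,y) \in \R \times \R^2$. It was introduced in \cite{zk} to describe ion-acoustic waves in a magnetised plasma. It is not integrable, but it conserves the mass $\int u^2$ and the energy $\int \frac12 |\nabla u|^2 - \frac13 u^3$. The scale-invariant Sobolev space is $\dot H^{-1/2}$. Herr and Kinoshita \cite{hk} proved local wellposedness in $H^s$ for $s>-1/2$ and global wellposedness in $H^1$; for global solutions of higher regularity see \cite{mp}.

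Let $Q$ be the positive radial decaying solution of $\Delta Q + Q^2 = Q$, and set $Q_c(\x) := cQ(\sqrt c\,\x)$. Then $Q_c(x-ct,y)$ solves \eqref{zk}. The following is known about perturbations of these solitons.

\begin{theorem}[Local asymptotic stability]\label{known}
If $\|u_0 - Q\|_{H^1} \leq \eps$ and $\eps$ is small, then
$$ u(t,\x) = Q_{c(t)}(\x - z(t)) + w(t,\x), $$
where
\begin{equation}\label{orbital}
|z(0)| + |c(t)-1| + \|w(t)\|_{H^1} \lesssim \eps \quad\hbox{for all } t.
\end{equation}
As $t \to +\infty$, $c(t)$ converges, $w(t,\cdot+z(t))$ tends weakly to zero, and $w(t)$ tends to zero in $L^2(\{x > \beta t - |y|\tan\theta\})$ whenever $\beta \gg \eps$ and $0 \leq \theta \leq \frac{\pi}{3} - \beta$.
\end{theorem}

Orbital stability is due to de Bouard \cite{bouard}, and the theorem as stated to Farah, Holmer, Roudenko and Yang \cite[Theorem 1.1]{fhry}. See \cite{cmps} for two dimensions and \cite{pv} for sums of solitons. These results do not describe $w$ in the region behind the soliton, which is where the radiation goes. In particular they leave open whether $w$ disperses at all.

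For the quartic generalised KdV equation, the corresponding question was answered by Tao \cite{tao}; see also Koch and Marzuola \cite{km}, and \cite{gpr} for the modified KdV equation. For ZK equations without solitons, scattering has been studied in high dimensions \cite{hk2} and for the cubic equation in the plane \cite{anjolras}, \cite{ck}. For \eqref{zk} itself, Segata \cite{segata} has constructed solutions which approach a prescribed free wave. We know of no scattering result for the Cauchy problem near a ZK soliton. Our main theorem supplies one. Write $U(t) := e^{-t\partial_x\Delta}$ and $e_1 := (1,0,0)$.

\begin{theorem}[Scattering]\label{main}
Let $0 < \sigma \leq 1/8$ and $Y := H^1(\R^3) \cap \dot H^{-1/2-\sigma}(\R^3)$. There exist $\eps_0, \delta > 0$, depending only on $\sigma$, with the following property. Suppose that
\begin{equation}\label{data}
\|u_0 - Q\|_Y + \|\langle \x\rangle^\sigma (u_0-Q)\|_{L^2} \leq \eps \leq \eps_0.
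\end{equation}
Then there are $c_+>0$, $w_+ \in Y$ and a $C^1$ path $z$, with $|c_+-1| + \|w_+\|_Y \lesssim \eps$, such that for all $t \geq 0$
$$ \|u(t) - Q_{c_+}(\cdot - z(t)) - U(t) w_+\|_Y + |z'(t) - c_+ e_1| \lesssim \eps \langle t\rangle^{-\delta}. $$
\end{theorem}

\begin{remark}
By Hardy's inequality, the theorem covers every perturbation which is small in $H^1 \cap \langle\x\rangle^{-s}L^2$ for some $s>1/2$. The exponent $1/2$ is the natural threshold. For $s<1/2$ the solitons $Q_c$, which do not disperse, tend to zero in this space as $c \to 0$.
\end{remark}

\begin{remark}
From the stability theory we use only \eqref{orbital} and the linear Liouville theorem of \cite{fhry}, quoted as Theorem \ref{liouville} below. The published proof of the latter contains a spectral condition that was checked numerically, and Theorem \ref{main} inherits this dependence.
\end{remark}

\begin{remark}
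We have not optimised $\delta$, and we do not reach the translation-invariant endpoint $\sigma=0$. That case would need a trilinear estimate with no logarithmic loss, such as the one recently found for the quadratic Schr\"odinger equation in \cite{bbc}.
\end{remark}

The proof is built on the main idea of \cite{tao}. The radiation $w$ solves \eqref{zk} with a forcing term that is localised near the soliton. This term loses a derivative, and we can only control it in $L^2_t$, not in $L^1_t$. But the soliton travels to the right and free waves travel to the left. Kato smoothing along the soliton's path then restores the derivative, and makes the waves emitted at different times almost orthogonal. As in \cite{km}, we express this orthogonality as a bound on a $2$-variation.

Two inputs which were available in \cite{tao} have to be supplied here. The first is the $L^2_t$ bound itself, since the proof of Theorem \ref{known} is by compactness. We obtain it in Section \ref{decay-sec}, using the exponential weights of Pego and Weinstein \cite{pw} and a splitting due to Mizumachi \cite{miz}, \cite{mt}.

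The second is a global perturbation theory. The nonlinearity is only quadratic and is strongly resonant, so Strichartz estimates do not suffice. In Section \ref{iter-sec} we bound it on a time interval of length $T$ with a loss of $\log^4 T$, by means of Duncan's algebraic Brascamp-Lieb inequality \cite{duncan}. In Section \ref{main-sec} we remove the loss by sorting the radiation according to its age. Old waves are localised, so their interactions are weak, and young waves are small. The proofs of two of the estimates are postponed to Section \ref{est-sec}.

\section{Notation}

Implied constants in $\lesssim$ may depend on $\sigma$, and $C$ denotes an absolute constant which may change from line to line. Frequencies are written $k = (\xi,\eta) \in \R\times\R^2$. The symbol of $U(t)$ is $e^{it\omega(k)}$, where
$$ \omega(k) := \xi|k|^2, \qquad V(k) := \nabla\omega(k) = (3\xi^2+|\eta|^2,\, 2\xi\eta). $$
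Expanding the cubic $\omega$ about $(k_1+k_2)/2$ gives, with $k = k_1+k_2$,
\begin{equation}\label{euler}
4\big(\omega(k_1)+\omega(k_2)-\omega(k)\big) = -3\omega(k) + (k_1-k_2)\cdot(V(k_1)-V(k_2)).
\end{equation}

We give $Y$ the norm $\|m(D) f\|_{L^2}$, where $m(k) := |k|^{-1/2-\sigma}+|k|$. Let $\varphi$ be a smooth radial function, on $\R$ or $\R^3$ according to context, which equals $1$ on the unit ball and vanishes outside the ball of radius $2$. We write $P_N$ for the dyadic Littlewood-Paley projections on $\R^3$, and $P^x_{>\mu} := 1 - \varphi(D_x/\mu)$.

Put $\LL := 1-\Delta-2Q$ and $\Lambda Q := \partial_c Q_c|_{c=1}$. Then
$$ \LL\Lambda Q = -Q, \quad \LL Q = -Q^2, \quad \langle \Lambda Q,Q\rangle>0, \quad \langle\Lambda Q,Q^2\rangle = \|Q\|_{L^2}^2. $$
The kernel of $\LL$ is spanned by the components of $\nabla Q$. If $v \perp Q$, then $\langle \LL v,v\rangle\geq0$, with equality only on this kernel \cite{kwong}, \cite{weinstein}. For $c$ near $1$, the function $Q_c$ and its derivatives in $\x$ and $c$ are $O(e^{-0.9|\x|})$.

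We set
$$ \A := \partial_x\LL, \qquad \A_0 := \partial_x(1-\Delta), \qquad \|v\|_{H^s_\pm} := \|e^{\pm x/10}v\|_{H^s}, $$
and $L^2_\pm := H^0_\pm$.

\section{Free evolution estimates}

We first recall some bounds which go back to Linares and Saut \cite{ls}.

\begin{proposition}[Dispersive and Strichartz estimates]
For all $\mu>0$,
\begin{align}
\|U(t)P^x_{>\mu}f\|_{L^\infty} &\lesssim \mu^{-1}|t|^{-4/3}\|f\|_{L^1}, \label{disp}\\
\|U(t)P^x_{>\mu}f\|_{L^3_tL^4_\x} &\lesssim \mu^{-1/4}\|f\|_{L^2}, \label{l34}\\
\|U(t)f\|_{L^4_{t,\x}} &\lesssim \|f\|_{L^2}. \label{l4}
\end{align}
\end{proposition}

\begin{proof}
After the Gaussian integration in $\eta$, the kernel of $U(t)\chi(D_x)$ is a constant multiple of
$$ \frac1t\int e^{i(x\xi+t\xi^3-|y|^2/(4t\xi))}\,\frac{\chi(\xi)}{\xi}\,d\xi. $$
The third derivative of the phase has modulus at least $6|t|$. Van der Corput's lemma gives \eqref{disp}, and the $TT^*$ argument gives \eqref{l34}. If $\chi$ is a bump function on a dyadic annulus, the kernel is $O(1/|t|)$ uniformly. Then $TT^*$ and Littlewood-Paley theory in $x$ give \eqref{l4}.
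\end{proof}

Suppose that $w$ is real and $w_t+(\Delta w+\iota w^2)_x = F$, where $\iota\in\{0,1\}$. For a weight $\zeta(t,\x)$, integration by parts yields
\begin{equation}\label{flux}
\begin{split}
\frac{d}{dt}\int\zeta w^2 = \int &(\zeta_t+\Delta\zeta_x)w^2 - \zeta_x|\nabla w|^2 - 2w_x\nabla\zeta\cdot\nabla w\\
&+ \frac{4\iota}{3}\zeta_xw^3 + 2\zeta wF.
\end{split}
\end{equation}
Let $\psi(x) := 1+\tanh(x/10)$, so that $\psi'\sim e^{-|x|/5}$ and $|\psi'''|\leq\psi'/25$.

\begin{lemma}[Kato smoothing]\label{kato}
Let $\ell$ be Lipschitz with $\ell'\geq1/2$. Let $w$ be either a real free wave or a smooth solution of \eqref{zk} of small mass. Then
$$ \int_0^\infty\!\!\int\psi'(x-\ell(t))(w^2+|\nabla w|^2)\,d\x\,dt \lesssim \int\psi(x-\ell(0))\,w(0)^2\,d\x. $$
\end{lemma}

\begin{proof}
Take $\zeta=\psi(x-\ell(t))$ in \eqref{flux}. The cubic term is absorbed, because
$$ \int\psi'|w|^3\leq\|w\|_{L^2}\|\sqrt{\psi'}w\|_{L^4}^2\lesssim\|w\|_{L^2}\int\psi'(w^2+|\nabla w|^2). \qedhere $$
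\end{proof}

The next estimate is the analogue for \eqref{zk} of the smoothing estimate in \cite{tao}. It allows the path to drift arbitrarily in the $y$ directions.

\begin{proposition}[Forcing along a path]\label{forcing}
Let $z=(z_1,z_2,z_3)$ be a $C^1$ path with $z_1'\geq1/2$. For every interval $J\subset[0,\infty)$,
$$ \Big\|\int_JU(-t)F(t)\,dt\Big\|_Y\lesssim\|e^{|\x-z(t)|/4}F\|_{L^2(J\times\R^3)}. $$
\end{proposition}

\begin{proof}
By duality we must bound $e^{-|\x-z(t)|/4}U(t)f$ in $L^2_{t,\x}$ by $\|m(D)^{-1}f\|_{L^2}$. Note that $e^{-|\x|/2}\lesssim\psi'(x)e^{-|y|/4}$. The part of $f$ with $|k|\gtrsim1$ is the divergence of a vector field with $L^2$ norm $O(\|f\|_{H^{-1}})$, and Lemma \ref{kato} applies to that field.

For $N\leq1$, Bernstein's inequality in $y$ gives
$$ \|U(t)P_Nf\|_{L^\infty_y}\lesssim N\|U(t)P_Nf\|_{L^2_y}. $$
By Lemma \ref{kato}, the contribution of $P_Nf$ is therefore at most a constant times $N\|P_Nf\|_{L^2}\lesssim N^{1/2-\sigma}\|m(D)^{-1}f\|_{L^2}$. This is summable in $N$.
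\end{proof}

\section{The iteration space}\label{iter-sec}

In this section functions may be complex-valued. For $f:I\to Y$ we write
$$ |f|_I := \sup_{t_0<\dots<t_n \text{ in } I}\Big(\sum_j\|f(t_{j+1})-f(t_j)\|_Y^2\Big)^{1/2} $$
for the $2$-variation; see \cite{hhk} for background. This seminorm is subadditive over adjacent intervals. We define
$$ \|u\|_{X(I)} := \sup_{t\in I}\|u(t)\|_Y+|U(-\cdot)u|_I, \qquad \N(u,v)(t) := \int_{\inf I}^tU(-s)(uv)_x(s)\,ds. $$

The following estimate is proved in Section \ref{tri-sec}. Without the factor $(\kappa M/N)^{1/4}$, and with a small power in place of the logarithm, it corresponds to the bilinear estimate of \cite{hk}. We shall need the extra factor.

\begin{proposition}[Trilinear estimate]\label{tri}
Let $|I|\leq T$. For $j=1,2,3$, let $f_j:I\to L^2$ have supremum and $2$-variation in $L^2$ at most $1$, and Fourier support in $|k|\sim N_j$. Suppose also that $f_3$ has Fourier support in $|\xi|\lesssim\kappa N_3$, where $0<\kappa\leq1$. Put $u_j(t):=U(t)f_j(t)$, $M:=\min_j N_j$ and $N:=\max_j N_j$. Then
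$$ \Big|\int_I\int u_1u_2\,\partial_xu_3\Big|\lesssim\log^4(2+TN^3)\Big(\frac{\kappa M}{N}\Big)^{1/4}\Big(\frac{N_3}{N_1N_2}\Big)^{1/2}. $$
\end{proposition}

Given $G\geq2$, let $P:=\varphi(D/G)-\varphi(2GD)$, and let $P'$ be the sharp Fourier projection onto $|\xi|\geq G^{-2}$. Then $\|Pf\|_Y\lesssim G\|f\|_{L^2}$.

\begin{corollary}[Nonlinear estimate]\label{nonlin}
Let $|I|\leq T$ and $\|u\|_{X(I)},\|v\|_{X(I)}\leq1$. Then
\begin{align}
|\N(u,v)|_I &\lesssim\log^4(2+T), \label{n1}\\
|\N(u,v)-P'\N(Pu,Pv)|_I &\lesssim G^{-\sigma/2}\log^4(2+T). \label{n2}
\end{align}
\end{corollary}

\begin{proof}
By duality, the $2$-variation is computed by testing against step functions $\sum_j1_{[t_j,t_{j+1})}\phi_j$ with $\sum_j\|m(D)^{-1}\phi_j\|_{L^2}^2\leq1$. After division by $m(D)$, these have bounded supremum and $2$-variation in $L^2$.

Put $n(N):=N^{1/2}m(N)=N^{-\sigma}+N^{3/2}$. By Proposition \ref{tri}, input frequencies $N_1,N_2$ and output frequency $N_3$ contribute $O(\kappa^{1/4}\Theta\log^4(2+TN^3))$, where
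$$ \Theta:=\Big(\frac MN\Big)^{1/4}\frac{n(N_3)}{n(N_1)n(N_2)}. $$
The two largest frequencies are comparable. If $N_3\sim N$, then $\Theta\sim(M/N)^{1/4}/n(M)$. Otherwise $N_3=M$, and since $n(M)\lesssim(N/M)^\sigma n(N)$ and $\sigma\leq1/8$, we have $\Theta\lesssim(M/N)^\sigma/n(N)$. In both cases
$$ \Theta\lesssim H^{-\sigma}, \qquad H:=\max(N,1/M)\geq1. $$
There are $O(\log^3(2+H))$ triples with a given value of $H$, and \eqref{n1} follows. Every term on the left of \eqref{n2} has either $H\gtrsim G$ or $\kappa\lesssim1/G$, and \eqref{n2} follows.
\end{proof}

For a free wave which was localised at a much earlier time, one gains a power of $T$. The proof is a space-time resonance argument in the spirit of \cite{gms}, based on \eqref{euler}. A different identity of this kind is used in \cite{segata}.

\begin{proposition}[Self-interaction of a localised wave]\label{self}
Let $2\leq G\leq R\leq T$ and $0\leq t_0\leq T/2$. Suppose that $\hat g$ is supported in $\frac1{2G}\leq|k|\leq2G$ and that $\|g\|_{L^2}+R^{-1}\||\x|g\|_{L^2}\leq1$. Put $A(t):=U(t-t_0)g$. Then for every interval $I\subset[T,2T]$,
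$$ |P'\N(A,A)|_I\lesssim G^C(R/T)^{1/14}\log^4T. $$
\end{proposition}

\begin{proof}
We may take $I=[T,2T]$. Let $s=t-t_0$, which is comparable to $T$, and put $b(s):=U(-s)[(U(s)g)^2]$. We must bound the $2$-variation of a primitive of $P'\partial_xb$. Up to a constant,
$$ \hat b(s,k)=\int e^{is\Psi}\hat g(k_1)\hat g(k_2)\,dk_1, $$
where $k_2=k-k_1$ and $\Psi=\omega(k_1)+\omega(k_2)-\omega(k)$. By \eqref{euler},
$$ 3\omega(k)e^{is\Psi}=4i\partial_se^{is\Psi}+\frac1{is}(k_1-k_2)\cdot\nabla_{k_1}e^{is\Psi}. $$
Integrating by parts in $k_1$, we obtain
\begin{equation}\label{ode}
\partial_sb=-\frac{3i}{4}\omega(D)b-\frac1{4s}\tilde b.
\end{equation}
Here $\tilde b$ is defined like $b$, with the amplitude $\operatorname{div}_{k_1}\big((k_1-k_2)\hat g(k_1)\hat g(k_2)\big)$. Thus $\tilde b$ is a sum of $O(1)$ terms $U(-s)[U(s)g'\,U(s)g'']$, in which $g',g''$ have Fourier support in the same annulus as $g$, and $\|g'\|_{L^2}\|g''\|_{L^2}\lesssim GR$.

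By \eqref{l4} we have $\|b\|_{L^2_{s,\x}}\lesssim1$ and $\|\tilde b\|_{L^2_{s,\x}}\lesssim GR$. By \eqref{ode},
$$ \Big|\frac{d}{ds}\|b\|_{L^2}^2\Big|\lesssim T^{-1}\|b\|_{L^2}\|\tilde b\|_{L^2}. $$
Averaging in $s$ gives $\sup_s\|b\|_{L^2}^2\lesssim GR/T$.

In $P'b$, at least one of the two factors has frequency $|\xi|\geq G^{-2}/2$. So \eqref{l34} and \eqref{l4} give $\|P'b\|_{L^{12/7}_sL^2_\x}\lesssim G^{1/2}$. Interpolating these two bounds, and then using \eqref{ode}, we find
$$ \|P'b\|_{L^2_{s,\x}}+\|\partial_sP'b\|_{L^2_{s,\x}}\lesssim G^C(R/T)^{1/14}. $$
The left side controls the $2$-variation of $P'b$ in $L^2$. Indeed, one applies Cauchy-Schwarz to increments over intervals shorter than $1$, and Sobolev embedding to the others.

On the Fourier support of $P'b$ we have $|k|\leq4G$ and $|\omega|\geq G^{-6}$. Now write \eqref{ode} as
$$ P'b=\frac{4i}{3}\omega(D)^{-1}P'\Big(\partial_sb+\frac{\tilde b}{4s}\Big). $$
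The primitive of the first term has just been estimated. To the second we apply \eqref{n1}, absorbing the bounded monotone factor $T/s$ into one of the inputs. It contributes $O(G^C(R/T)\log^4T)$.
\end{proof}

\section{Local decay of the radiation}\label{decay-sec}

Assume \eqref{data}. Until the end of the bootstrap in Section \ref{main-sec} we also assume that $u_0-Q\in C_c^\infty$. Then $u$ is continuous in time with values in every $H^s$. None of our bounds will depend on this assumption.

By the implicit function theorem, we may choose $c,z$ in \eqref{orbital} to be $C^1$ and such that $v(t,\x):=w(t,\x+z(t))$ satisfies
\begin{equation}\label{orth}
\langle v,Q^2\rangle=0,\qquad\langle v,\nabla Q\rangle=0.
\end{equation}
From \eqref{data} and \eqref{orbital},
\begin{equation}\label{w0}
\|w(0)\|_Y+\|\langle\x\rangle^\sigma w(0)\|_{L^2}\lesssim\eps.
\end{equation}
The radiation solves the forced equation
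\begin{equation}\label{weq}
w_t+(\Delta w+w^2)_x=E,
\end{equation}
where
$$ E(t,\x+z(t))=-2(Q_cv)_x-c'\partial_cQ_c+(z'-ce_1)\cdot\nabla Q_c. $$
Equivalently,
\begin{equation}\label{veq}
\begin{split}
v_t=\A v&+(z'-e_1)\cdot\nabla v-\big(v^2+2(Q_c-Q)v\big)_x\\
&-c'\partial_cQ_c+(z'-ce_1)\cdot\nabla Q_c.
\end{split}
\end{equation}
Define
$$ d(t)^2:=\int e^{-|\x|}v^2,\qquad\D(t):=\int e^{-|\x|}(v^2+|\nabla v|^2). $$
Pair \eqref{veq} with $Q^2$ and $\nabla Q$, and use \eqref{orth}. The resulting matrix for $(c',z'-ce_1)$ is within $O(\eps)$ of an invertible diagonal matrix, so
\begin{equation}\label{mod}
|c'|+|z'-ce_1|\lesssim d(t).
\end{equation}
In particular $z_1'\geq3/4$ and $|z(t)|\lesssim\langle t\rangle$, and
\begin{equation}\label{Ebound}
\|e^{|\x-z(t)|/4}E(t)\|_{L^2}^2\lesssim\D(t)\lesssim\eps^2.
\end{equation}

The following linear estimate is proved in Section \ref{lin-sec}.

\begin{proposition}[Linearised flow]\label{lin}
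Let $v\in L^2([0,T];H^1_+)$ solve
$$ v_t=\A v+\alpha(t)\Lambda Q+\beta(t)\cdot\nabla Q+F,\qquad v(0)=0, $$
with $\alpha,\beta\in L^2([0,T])$. Then, uniformly in $T$,
$$ \|v\|_{L^2_tH^1_+}\lesssim\|F\|_{L^2_tH^{-1}_+}+\|\langle v,Q^2\rangle\|_{L^2_t}+\|\langle v,\nabla Q\rangle\|_{L^2_t}. $$
\end{proposition}

\begin{proposition}[Local decay]\label{local}
For all $T\geq0$,
$$ d(T)^2+\int_T^\infty\D(t)\,dt\lesssim\eps^2\langle T\rangle^{-2\sigma}. $$
\end{proposition}

\begin{proof}
Following \cite{miz} and \cite{mt}, let $\tilde u$ be the solution of \eqref{zk} with data $w(0)$. The conservation laws give $\|\tilde u(t)\|_{H^1}\lesssim\eps$. Put
$$ v_1(t,\x):=\tilde u(t,\x+z(t)),\qquad v_2:=v-v_1. $$
Then $v_2(0)=0$. Applying \eqref{flux} to $u$ and $\tilde u$ with bounded truncations of $e^{x/5}$, and then Gronwall's inequality, shows that $v_2\in L^2([0,T'];H^1_+)$ for every finite $T'$.

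Let $\theta>0$ be a small absolute constant, and put $\rho(t):=e^{-\theta(T-t)_+}$. Apply Lemma \ref{kato} to $\tilde u$ with $\ell(t)=z_1(t)+10\theta(T-t)_+$. Since $\psi'(x-h)\geq e^{-h/5}\psi'(x)$ for $h\geq0$, we obtain from \eqref{w0} that
\begin{equation}\label{v1}
\begin{split}
\int_0^\infty\rho^2\int e^{-|\x|}(v_1^2+|\nabla v_1|^2)&\lesssim\int\psi(x-z_1(0)-10\theta T)\,w(0)^2\\
&\lesssim_\theta\eps^2\langle T\rangle^{-2\sigma}.
\end{split}
\end{equation}

The function $v_2$ solves the equation of Proposition \ref{lin} with $\alpha=-c'$, $\beta=z'-ce_1$, and
\begin{align*}
F={}&(z'-e_1)\cdot\nabla v_2-\big((v+v_1)v_2+2(Q_c-Q)v_2+2Q_cv_1\big)_x\\
&-c'(\partial_cQ_c-\Lambda Q)+(z'-ce_1)\cdot\nabla(Q_c-Q).
\end{align*}
We use the embedding $H^1\subset L^4$, the bound \eqref{mod}, and the inequality $d\lesssim\|v_2\|_{L^2_+}+\|e^{-|\x|/2}v_1\|_{L^2}$. Together with \eqref{orth}, they give
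$$ \|F\|_{H^{-1}_+}+|\langle v_2,Q^2\rangle|+|\langle v_2,\nabla Q\rangle|\lesssim\eps\|v_2\|_{H^1_+}+\|e^{-|\x|/2}v_1\|_{L^2}. $$
Now apply Proposition \ref{lin} to $\rho v_2$, whose forcing term is $\rho F+\rho'v_2$. On $[0,T']$ we get
$$ \|\rho v_2\|_{L^2_tH^1_+}\lesssim(\eps+\theta)\|\rho v_2\|_{L^2_tH^1_+}+\|\rho e^{-|\x|/2}v_1\|_{L^2_{t,\x}}. $$
Fix $\theta$ so small that the first term can be absorbed, and let $T'\to\infty$. With \eqref{v1}, this bounds $\int_T^\infty\D$.

Finally, take $\zeta=e^{-\langle\x-z(t)\rangle}$ in \eqref{flux}. By \eqref{Ebound} we have $|\frac d{dt}\int\zeta w^2|\lesssim\D$. Hence $d(T)^2\lesssim\int_T^{T+1}\D$.
\end{proof}

\begin{lemma}[Spatial localisation]\label{tail}
For $t\geq0$ and $R\geq1$,
$$ \|w(t)\|_{L^2(|\x|\geq R)}\lesssim\eps\big(R^{-\sigma}+(\langle t\rangle/R)^{1/2}\big). $$
\end{lemma}

\begin{proof}
By \eqref{orbital} we may assume that $R\gg\langle t\rangle$, so that $|z|\leq R/4$ on $[0,t]$. Take $\zeta=1-\varphi(2\x/R)$ in \eqref{flux}. By \eqref{orbital} and \eqref{Ebound}, the right side is $O(\eps^2/R)$. The initial value is $O(\eps^2R^{-2\sigma})$ by \eqref{w0}.
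\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-sec}

Let $f(t):=U(-t)w(t)$, which is a $C^1$ function with values in $Y$. We shall choose $0<\delta<\sigma$ and $K\geq1$, depending only on $\sigma$, and prove that
\begin{equation}\label{boot}
|f|_{[t,T_*]}\leq K\eps\langle t\rangle^{-\delta}\qquad\hbox{for all }0\leq t\leq T_*<\infty.
\end{equation}
By continuity in $T_*$, we may assume \eqref{boot} with $2K$ in place of $K$. With \eqref{w0}, this gives $\|w\|_{X([0,T_*])}\lesssim K\eps$.

By \eqref{weq}, we have $f'=U(-t)E-U(-t)(w^2)_x$. Apply Proposition \ref{forcing} on each interval of a partition, and add the squares. By \eqref{Ebound} and Proposition \ref{local},
\begin{equation}\label{forced}
\Big|\int_0^{\cdot}U(-s)E(s)\,ds\Big|_{[t,T_*]}\lesssim\Big(\int_t^\infty\D\Big)^{1/2}\lesssim\eps\langle t\rangle^{-\sigma}.
\end{equation}
We take $K$ to be twice the implied constant. Then \eqref{boot} follows for small $\eps$, by summation over dyadic intervals, once we know that
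\begin{equation}\label{goal}
|\N(w,w)|_I\lesssim K^2\eps^2T^{-\delta},\qquad I:=[T,2T]\cap[0,T_*],\quad 1\leq T\leq T_*.
\end{equation}
The interval $[0,1]$, and any bounded range of $T$, are covered by \eqref{n1}. So we may assume that $T$ is large.

Let $\gamma>0$ be small depending on $\sigma$, and put
$$ G:=T^\gamma,\qquad\delta:=\gamma\sigma/4. $$
By \eqref{n2}, it suffices to prove \eqref{goal} for $P'\N(Pw,Pw)$.

We approximate $Pw$ on $I$ in two ways, by free waves launched at the times
$$ t_1:=T^{1/10},\qquad t_2:=T^{19/20}. $$
Put $R_j:=T^{1/100}t_j$ and $\mu:=T^{-1/100}/R_1$. Let $g_j:=1_{|\x|\leq R_j}w(t_j)$, and define
$$ A_1(t):=U(t-t_1)P^x_{>\mu}Pg_1,\qquad A_2(t):=U(t-t_2)Pg_2,\qquad W_j:=Pw-A_j. $$
By Lemma \ref{tail}, $\|w(t_j)-g_j\|_{L^2}\lesssim\eps T^{-\sigma/100}$. Since $g_1$ is supported in $|x|\leq R_1$, we also have
$$ \|(1-P^x_{>\mu})g_1\|_{L^2}\lesssim(\mu R_1)^{1/2}\eps=\eps T^{-1/200}. $$
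The bootstrap hypothesis bounds $w-U(t-t_j)w(t_j)$ in $X(I)$ by $O(K\eps t_j^{-\delta})$. Therefore
\begin{equation}\label{W}
\|W_j\|_{X(I)}\lesssim K\eps t_j^{-\delta}+G\eps T^{-\sigma/100}\lesssim K\eps t_j^{-\delta}.
\end{equation}

We now expand
$$ (Pw)^2=A_2^2+2A_1W_2+(2W_1-W_2)W_2 $$
and estimate the three terms in turn.

For the first term we use Proposition \ref{self}, with $R=R_2=T^{24/25}$ and $g$ a multiple of $Pg_2/\eps$. This gives
$$ |P'\N(A_2,A_2)|_I\lesssim\eps^2G^CT^{-1/350}\log^4T. $$

For the second term, \eqref{disp} and Cauchy-Schwarz give
$$ \|A_1\|_{L^1_tL^\infty_\x(I\times\R^3)}\lesssim\mu^{-1}T^{-1/3}R_1^{3/2}\eps\leq\eps T^{-1/25}. $$
The product $A_1W_2$ has frequencies $|k|\leq4G$. Bounding the $2$-variation by the total variation, we get
$$ |P'\N(A_1,W_2)|_I\lesssim G^2\|A_1\|_{L^1_tL^\infty_\x}\|W_2\|_{L^\infty_tL^2_\x}\lesssim K\eps^2G^2T^{-1/25}. $$

For the third term, \eqref{n1} and \eqref{W} give
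$$ |P'\N(2W_1-W_2,W_2)|_I\lesssim K^2\eps^2(t_1t_2)^{-\delta}\log^4T=K^2\eps^2T^{-21\delta/20}\log^4T. $$
For small $\gamma$, all three bounds are $O(K^2\eps^2T^{-\delta})$. This proves \eqref{goal}, and hence \eqref{boot}.

Now let $u_0$ be any function satisfying \eqref{data}. By truncation and mollification, it is an $H^1$ limit of data in $Q+C_c^\infty$ which obey \eqref{data} with $O(\eps)$ in place of $\eps$. The solutions and the parameters $c(t),z(t)$ converge at each time. So the estimates
$$ \|f(t')-f(t)\|_Y\lesssim\eps\langle t\rangle^{-\delta}\quad(t'\geq t),\qquad d(t)\lesssim\eps\langle t\rangle^{-\sigma} $$
pass to the limit. Thus $f(t)$ converges in $Y$ to some $w_+$ of norm $O(\eps)$, and
$$ \|w(t)-U(t)w_+\|_Y\lesssim\eps\langle t\rangle^{-\delta}. $$
By conservation of mass,
$$ \|u_0\|_{L^2}^2=c(t)^{1/2}\|Q\|_{L^2}^2+O(d(t))+\|w(t)\|_{L^2}^2. $$
Hence $c(t)=c_++O(\eps\langle t\rangle^{-\delta})$ for some $c_+=1+O(\eps)$. The bound for $z'$ follows from \eqref{mod}, whose derivation needs only $H^1$ regularity. This proves Theorem \ref{main}.

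\section{Proof of estimates}\label{est-sec}

It remains to prove Propositions \ref{tri} and \ref{lin}.

\subsection{Proof of Proposition \ref{tri}}\label{tri-sec}

We use the polynomial case of the main theorem of Duncan \cite{duncan}, which rests on work of Zhang \cite{zhang} and Zorin-Kranich \cite{zorin}.

\begin{theorem}[Algebraic Brascamp-Lieb inequality]\label{abl}
Let $B_j:\R^n\to\R^{n_j}$ be finitely many polynomial maps, and let $p_j\in[0,1]$ satisfy $\sum_jp_jn_j=n$. For $\zeta\in\R^n$, let $\mathrm{BL}(\zeta)\in(0,\infty]$ be the best constant in the linear inequality
$$ \int_{\R^n}\prod_jh_j(dB_j(\zeta)v)^{p_j}\,dv\leq\mathrm{BL}(\zeta)\prod_j\Big(\int h_j\Big)^{p_j},\qquad h_j\geq0. $$
Then for all $h_j\geq0$,
$$ \int_{\R^n}\prod_jh_j(B_j(\zeta))^{p_j}\frac{d\zeta}{\mathrm{BL}(\zeta)}\lesssim\prod_j\Big(\int h_j\Big)^{p_j}. $$
The constant depends only on the dimensions, the exponents and the degrees.
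\end{theorem}

\emph{Reductions.} Rescale so that $N=1$. Extend $f_j$ by zero outside $I$, and let $F_j(s,k)$ be the modulus of its spacetime Fourier transform. We have
$$ \|f_j\|_{L^2_{t,\x}}^2\leq T,\qquad\|f_j(\cdot+\tau)-f_j\|_{L^2_{t,\x}}^2\lesssim|\tau|, $$
the second bound coming from the $2$-variation. So $F_j$ splits into pieces supported in $|s|\lesssim L_j$, for dyadic $L_j\geq1/T$, with $L^2$ norms $O(L_j^{-1/2})$. We fix one such piece for each $j$, and still call it $F_j$.

All integrals below are taken with respect to $ds_1ds_2dk_1dk_2$, with
$$ k_1+k_2+k_3=0,\qquad s_1+s_2+s_3=-\Phi,\qquad\Phi:=\omega(k_1)+\omega(k_2)+\omega(k_3). $$
We abbreviate $F_j=F_j(s_j,k_j)$ and $V_j=V(k_j)$. Let $k_*=(\xi_*,\eta_*)$ be the shortest of the three frequencies, and put
$$ \lambda:=|k_*|\sim M,\qquad r:=(\xi_1^2+\xi_2^2+\xi_3^2)^{1/2},\qquad\nu:=\lambda r+|\xi_*|\lesssim\lambda. $$
For each $j$ we have $|\xi_j|/|k_j|\lesssim\nu/\lambda$. Therefore
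$$ |\xi_3|\lesssim N_3\kappa^{1/4}(\nu/\lambda)^{3/4}. $$
Since $N_1N_2N_3\sim M$, the proposition follows by summation in the $L_j$ from the symmetric estimate
\begin{equation}\label{sym}
\int\frac{\nu^{3/4}}{\lambda^{1/2}}F_1F_2F_3\lesssim\frac{\log^{1/2}(2+T)}{\max(1,L)^{1/2}}\prod_{j=1}^3L_j^{1/2}\|F_j\|_{L^2},
\end{equation}
where $L:=\max_jL_j$. The weight on the left is bounded.

Foliating in $s$ and using \eqref{l4}, we see that the function with spacetime Fourier transform $F_j(\tau-\omega(k),k)$ has $L^4$ norm $O(L_j^{1/2}\|F_j\|_{L^2})$. By Plancherel and H\"older,
\begin{equation}\label{easy}
\int F_1F_2F_3\lesssim L^{-1/2}\prod_jL_j^{1/2}\|F_j\|_{L^2}.
\end{equation}
This proves \eqref{sym} when $L\geq1$. Assume from now on that $L<1$, so that $T>1$. Let $c_0$ be a small constant.

\emph{The non-resonant region $|\Phi|\geq c_0\nu$.} Here $L\gtrsim\nu$, so the weight in \eqref{sym} is $O(L^{1/2}\nu^{1/4}\lambda^{-1/2})$. Let $C_0$ be large depending on $c_0$. Where $\nu\leq C_0\lambda^2$, we conclude by \eqref{easy}.

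Where $\nu>C_0\lambda^2$, the number $\lambda$ is small. We claim that then $|V_i-V_l|\gtrsim\nu$ for all $i\neq l$. If one of $k_i,k_l$ is $k_*$, the first components differ by $\gtrsim1$. Otherwise the claim follows from \eqref{euler}, because $|\omega(k_*)|\leq\lambda^2\nu\ll|\Phi|$.

By almost orthogonality, we may restrict each frequency to a cube of side $M$. Let $L=L_j$, and let $i,l$ be the other two indices. For fixed $k_j$, the function $\Phi$ is a polynomial of degree at most two in $k_i$, with gradient $V_i-V_l$. Its regular level sets have area $O(M^2)$ in the cube. In the present region,
$$ \nu^{1/2}\lambda^{-1}\lesssim\nu^{-1/2}\lambda^{-1}|V_i-V_l|\lesssim M^{-2}|V_i-V_l|. $$
Hence, integrating over this region only, and writing $\delta_0$ for the Dirac mass,
$$ \sup_{k_j,\tau}\int\nu^{1/2}\lambda^{-1}\delta_0(\Phi-\tau)\,dk_i\lesssim1. $$
By Cauchy-Schwarz, $\int\nu^{1/4}\lambda^{-1/2}F_1F_2F_3\lesssim(L_iL_l)^{1/2}\prod_n\|F_n\|_{L^2}$ on this region. This gives \eqref{sym} there.

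\emph{The resonant region $|\Phi|<c_0\nu$.} Define the vector
$$ \bb=(\bb^x,\bb^y):=(V_1-V_3)\times(V_2-V_3). $$
It vanishes when the three group velocities are collinear. For a polynomial $h(k_1,k_2)$, put
$$ Dh:=|\bb\cdot\nabla_{k_1}h|+|\bb\cdot\nabla_{k_2}h|. $$

\begin{lemma}\label{bl}
For every polynomial $h$ of degree at most two and every $g\geq0$,
$$ \int\big(g(h)\,Dh\big)^{1/2}F_1F_2F_3\lesssim\|g\|_{L^1(\R)}^{1/2}\prod_jL_j^{1/2}\|F_j\|_{L^2}. $$
\end{lemma}

\begin{proof}
Apply Theorem \ref{abl} on $\R^8$ to the seven maps $(s_j,k_j)$, $s_j$ and $h$, with all exponents equal to $1/2$. The scaling condition is $(3\cdot4+3+1)/2=8$. The functions are $F_j^2$, $1_{|s|\lesssim L_j}$ and $g$. We need to show that $\mathrm{BL}\lesssim(Dh)^{-1/2}$ wherever $Dh\neq0$.

Fix such a point, and put $a_i:=V_i-V_3$, so that $d\Phi=a_1\cdot dk_1+a_2\cdot dk_2$. By Cauchy-Schwarz in the three variables $s_j$, it is enough to bound
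\begin{equation}\label{linear}
\int\delta_0(a_1\cdot k_1+a_2\cdot k_2-\tau)\,g(dh(k_1,k_2))^{1/2}\prod_j\phi_j(k_j)\,dk_1dk_2
\end{equation}
by $O\big((Dh)^{-1/2}\|g\|_{L^1}^{1/2}\prod_j\|\phi_j\|_{L^2}\big)$. After a translation we may take $\tau=0$.

Write $k_j=\gamma_j\bb/|\bb|+k_j'$ with $k_j'\perp\bb$. The Dirac mass does not involve the $\gamma_j$. The argument of $g$ is $\alpha_1\gamma_1+\alpha_2\gamma_2$ plus a function of $k'$, where $|\alpha_1|+|\alpha_2|=Dh/|\bb|$. Suppose that $|\alpha_1|\geq|\alpha_2|$; the other case is symmetric. Apply Cauchy-Schwarz in $(\gamma_1,\gamma_2)$, grouping $\phi_1$ with $\phi_3$ and $\phi_2$ with $g^{1/2}$. This produces the factor $|\alpha_1|^{-1/2}\|g\|_{L^1}^{1/2}$, and replaces each $\phi_j$ by its $L^2$ norm in $\gamma_j$.

On the plane $\bb^\perp$ use the coordinates $(a_1\cdot k',a_2\cdot k')$, whose Jacobian is $|\bb|$. On the support of the Dirac mass, we can write
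$$ k_1'=(X_1,X_1+X_2),\quad k_2'=(X_3-X_1,-X_1),\quad k_3'=-(X_3,X_2), $$
and the measure is $|\bb|^{-2}dX$. The Loomis-Whitney inequality now gives the factor $|\bb|^{-2}|\bb|^{3/2}$. Since $|\alpha_1||\bb|\sim Dh$, the bound for \eqref{linear} follows.
\end{proof}

Let $\mathcal P$ be the family consisting of the nine coordinates of $k_1,k_2,k_3$ and the two polynomials
$$ \eta_1\wedge\eta_2,\qquad\Gamma:=\sum_j(3\xi_j^2-|\eta_j|^2). $$
Up to signs, it is invariant under permutations of the indices. Put
$$ \Omega:=\sum_{h\in\mathcal P}\frac{Dh}{|h|}. $$

\begin{lemma}\label{geom}
At every point of the resonant region where no $h\in\mathcal P$ vanishes, we have $\nu\lesssim\lambda r$ and $\Omega\gtrsim r\lambda^{1/2}$.
\end{lemma}

\begin{proof}
Relabel so that $k_*=k_3$. Then $-2k_1\cdot k_2=|k_1|^2+|k_2|^2-|k_3|^2\sim1$. Put
$$ \varpi:=\xi_1\eta_2-\xi_2\eta_1=\xi_3\eta_1-\xi_1\eta_3=\xi_2\eta_3-\xi_3\eta_2. $$
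A direct calculation gives
\begin{align*}
\Phi&=3\xi_1\xi_2\xi_3+\xi_1\,\eta_2\cdot\eta_3+\xi_2\,\eta_1\cdot\eta_3+\xi_3\,\eta_1\cdot\eta_2\\
&=3\xi_3\,k_1\cdot k_2+\varpi\cdot(\eta_1-\eta_2).
\end{align*}
The first line shows that $\Phi=\xi_3\,k_1\cdot k_2+O(\lambda r)$. Since $|\Phi|<c_0\nu$, we get $|\xi_3|\lesssim\lambda r$, and so $\nu\sim\lambda r$. The second line shows that $|\xi_3|\lesssim|\Phi|+|\varpi|$. The formulae for $\varpi$ give $\lambda r\lesssim|\varpi|+|\xi_3|$ and $|\varpi|\lesssim\nu$. Hence $|\varpi|\sim\lambda r$.

Let $(\mathsf e,\mathsf f)$ be an orthonormal basis of the plane of triples with sum zero, with $\mathsf e_j=\xi_j/r$. Then
$$ \xi_j=r\mathsf e_j,\qquad\eta_j=\mathsf e_jp+\mathsf f_jq $$
for some $p,q\in\R^2$, and $r^2+|p|^2+|q|^2\sim1$. Put $S:=p\wedge q$. We have
$$ \varpi=\pm\frac{rq}{\sqrt3},\qquad\eta_1\wedge\eta_2=\pm\frac{S}{\sqrt3},\qquad\Gamma=3r^2-|p|^2-|q|^2. $$
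In particular $|q|\sim\lambda$.

For some angle $\vartheta$, and up to the sign of $\mathsf f$, we have $\mathsf e_j+i\mathsf f_j=\sqrt{2/3}\,e^{i(\vartheta+2\pi j/3)}$. So $\mathsf e_j^2+\mathsf f_j^2=2/3$, and the three points $(\mathsf e_j^2,\mathsf e_j\mathsf f_j)$ form an equilateral triangle of fixed size. Up to a vector independent of $j$,
$$ V_j=\mathsf e_j^2\,(\Gamma+2|p|^2,\,2rp)+\mathsf e_j\mathsf f_j\,(2p\cdot q,\,2rq). $$
Write $q^\perp=(-q_2,q_1)$. Taking the cross product and using $|p|^2q-(p\cdot q)p=Sp^\perp$, we find that $\bb$ is a non-zero absolute constant times
\begin{equation}\label{b}
r\,\big(2rS,\ \Gamma q^\perp-2Sp\big).
\end{equation}

Put $\theta:=|S|/\lambda$. The choice $h=\xi_3$ gives
$$ \Omega\gtrsim\frac{r^2|S|}{\lambda r}=r\theta. $$
The two coordinates of $\eta_3$ give $\Omega\gtrsim|\bb^y|/\lambda\gtrsim r(|\Gamma|-O(\theta))$. Hence $\Omega\gtrsim r(\theta+|\Gamma|)$. This proves the lemma unless $\theta$ and $|\Gamma|$ are both smaller than a small constant, which we now assume. Then $r\sim1$ and $|p|+|q|\sim1$.

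Up to constants, $Dh$ is the larger of the moduli of the derivatives of $h$ along the two variations $(\mathsf e_j\bb)_j$ and $(\mathsf f_j\bb)_j$ of $(k_j)_j$. Keep the basis fixed, and normalise $\bb$ to equal \eqref{b}. The first variation moves $(r,p)$ in the direction $\bb$. The second moves $q$ in the direction $\bb^y$, and does not change $r$ or $p$ to first order.

Along the first variation, the derivative of $\Gamma$ is
$$ 6r\bb^x-2p\cdot\bb^y=2rS(6r^2+\Gamma+2|p|^2). $$
Therefore
\begin{equation}\label{o1}
\Omega\gtrsim\frac{|S|}{|\Gamma|}=\frac{\theta\lambda}{|\Gamma|}.
\end{equation}
The derivatives of $S$ along the two variations are
$$ \bb^y\wedge q=-r(\Gamma|q|^2+2S^2),\qquad p\wedge\bb^y=r\Gamma\,p\cdot q. $$
Since $\theta$ is small, $|q|^2+|p\cdot q|\geq|q|(|q|+|p|)-|S|\gtrsim\lambda$. Therefore
\begin{equation}\label{o2}
\Omega\gtrsim\frac{|\Gamma|\lambda-O(S^2)}{|S|}=\frac{|\Gamma|}{\theta}-O(\theta\lambda).
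\end{equation}
Use \eqref{o1} if $|\Gamma|\leq\theta\lambda^{1/2}$, and \eqref{o2} otherwise. In either case $\Omega\gtrsim\lambda^{1/2}$.
\end{proof}

By Lemma \ref{geom}, in the resonant region
$$ \nu^{3/4}\lambda^{-1/2}\lesssim r^{3/4}\lambda^{1/4}\lesssim\Omega^{1/2}. $$
Let $\varrho:=(2+T)^{-8}$. On the set where $|h|\geq\varrho$ for all $h\in\mathcal P$, apply Lemma \ref{bl} to each $h$, with $g(a)=|a|^{-1}1_{\varrho\leq|a|\lesssim1}$. Since $\|g\|_{L^1}\lesssim\log(2+T)$, this gives \eqref{sym} there.

The remaining frequencies $(k_1,k_2)$ lie in a bounded set $Z\subset\R^6$, on which one of finitely many fixed non-zero polynomials of degree at most two is smaller than $\varrho$. Thus $|Z|\lesssim\varrho^{1/2}$. By Young's inequality,
$$ \|\phi_1(k_1)\phi_2(k_2)\phi_3(k_3)\|_{L^{4/3}(\R^6)}\leq\prod_j\|\phi_j\|_{L^2}. $$
Integrating first in $s_1,s_2$ and then using H\"older's inequality, we bound the contribution of $Z$ by $O(\varrho^{1/8}L_1^{1/2}\prod_j\|F_j\|_{L^2})$. This is consistent with \eqref{sym}, because $(L_2L_3)^{1/2}\geq1/T$. Proposition \ref{tri} is proved.

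\subsection{Proof of Proposition \ref{lin}}\label{lin-sec}

We need the following result, which is the linear Liouville property in \cite[Section 2]{fhry}.

\begin{theorem}[Linear Liouville theorem]\label{liouville}
Let $v$ be a real solution on $\R\times\R^3$ of
$$ v_t=\A v+\alpha(t)\Lambda Q+\beta(t)\cdot\nabla Q. $$
If $v$ satisfies \eqref{orth} for all $t$, and $\langle x\rangle^{1/2}v\in L^\infty_tH^2$, then $v\equiv0$.
\end{theorem}

Let $\mathcal K$ be the span of $\Lambda Q$ and the components of $\nabla Q$. Since $\A\nabla Q=0$ and $\A\Lambda Q=-Q_x$, the operator $\A$ preserves $\mathcal K$ and is nilpotent on it. Let $\Pi$ be the projection along $\mathcal K$ onto the subspace defined by \eqref{orth}. It is bounded on each $H^s_+$, and $\Pi\A=\Pi\A\Pi$.

After conjugation by $e^{x/10}$, the operator $\A_0$ becomes a Fourier multiplier whose symbol has real part
\begin{equation}\label{symbol}
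-\tfrac1{10}\big(\tfrac{99}{100}+3\xi^2+|\eta|^2\big).
\end{equation}
So $e^{t\A_0}$ decays exponentially on $L^2_+$, and it maps $H^{-1}_+$ to $L^2_+$ with norm $O(t^{-1/2})$. Also, the solution of $v_t=\A_0v+F$ with $v(0)=0$ obeys
\begin{equation}\label{parab}
\|v\|_{L^2_tH^1_+}\lesssim\|F\|_{L^2_tH^{-1}_+}.
\end{equation}

\begin{lemma}\label{eigen}
Suppose that $v\in L^2_+$ is complex-valued, $\operatorname{Re}\lambda\geq0$, and $(\A-\lambda)v\in\mathcal K$. Then $v\in\mathcal K$.
\end{lemma}

\begin{proof}
By \eqref{symbol}, the operator $(\lambda-\A_0)^{-1}$ gains two derivatives. Hence $v\in H^s_+$ for all $s$, and $Qv$ is a Schwartz function.

Suppose first that $\lambda=0$, so that $\A v=\alpha\Lambda Q+\beta\cdot\nabla Q$. The functions $Q$ and
$$ p_j:=\int_{-\infty}^x\partial_{y_j}Q\,dx',\qquad j=1,2, $$
lie in every $H^s_-$ and are annihilated by $\LL\partial_x$. So they are orthogonal to $\A v$. Pairing with $Q$ gives $\alpha=0$. We have $\langle Q_x,p_j\rangle=0$, and by parity $\langle\partial_{y_i}Q,p_j\rangle=0$ for $i\neq j$, whereas
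$$ \langle\partial_{y_j}Q,p_j\rangle=\frac12\int\Big(\int\partial_{y_j}Q\,dx\Big)^2dy>0. $$
So pairing with the $p_j$ leaves $\A v=\beta_1Q_x$. As $\partial_x$ is injective on $L^2_+$, the function $v':=v+\beta_1\Lambda Q$ satisfies $\LL v'=0$. Then $v'=(1-\Delta)^{-1}(2Qv')$ is in $L^2$, so it lies in the span of $\nabla Q$.

Now let $\lambda\neq0$. Since $\A-\lambda$ is invertible on $\mathcal K$, we may assume that $\A v=\lambda v$. Put $g:=2Qv$. Then $v$ is the limit in $L^2_+$, as $\gamma\downarrow0$, of
$$ v_\gamma:=-(\lambda+\gamma-\A_0)^{-1}g_x. $$
For $\gamma>0$ the resolvents in $L^2_+$ and in $L^2$ agree on $g_x$, because both are Laplace transforms of the same free flow. Thus
$$ \hat v_\gamma=\frac{-i\xi\hat g}{\lambda+\gamma-i\chi(k)},\qquad\chi(k):=\xi(1+|k|^2). $$

If $\operatorname{Re}\lambda>0$, this shows that $v$ is Schwartz. Then $\lambda\langle v,Q\rangle=0$, and
$$ (\operatorname{Re}\lambda)\langle\LL v,v\rangle=\operatorname{Re}\langle\partial_x\LL v,\LL v\rangle=0. $$
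By the positivity of $\LL$ on $Q^\perp$, we get $v\in\mathcal K$.

If $\lambda=i\tau$ with $\tau\neq0$ real, we use Agmon's argument \cite{agmon}. The number $\int v\bar g=2\int Q|v|^2$ is real. Taking the imaginary part of $\int\hat v_\gamma\overline{\hat g}$ and letting $\gamma\downarrow0$, we obtain
$$ \int\xi|\hat g|^2\,\delta_0(\tau-\chi(k))\,dk=0. $$
On the surface $\chi=\tau$ the variable $\xi$ has the sign of $\tau$. Hence $\hat g$ vanishes on this surface. Since $\partial_\xi\chi\geq1$, the surface is a graph over the $\eta$ plane, and Taylor's formula in $\xi$ shows that $\xi\hat g/(\tau-\chi)$ is Schwartz. By dominated convergence, $v$ is Schwartz. Theorem \ref{liouville} now applies to $\operatorname{Re}(e^{i\tau t}\Pi v)$, and gives $\Pi v=0$.
\end{proof}

Duhamel's formula
$$ e^{t\A}=e^{t\A_0}-2\int_0^te^{(t-s)\A_0}\partial_xQ\,e^{s\A}\,ds $$
defines a strongly continuous semigroup on $L^2_+$. For $t>0$, the operator $e^{t\A_0}\partial_xQ$ is compact, with norm $O(t^{-1/2})$. By dominated convergence, the integral sends weakly null sequences to null sequences, so it is compact too.

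It follows that $\Pi e^{t\A}\Pi$ differs from $e^{t\A_0}$ by a compact operator. Hence the semigroup $\Pi e^{t\A}$ on the range of $\Pi$ has essential spectral radius less than one. Its generator $\Pi\A$ has no eigenvalue with $\operatorname{Re}\lambda\geq0$, by Lemma \ref{eigen}. A semigroup with these two properties decays exponentially \cite[Section V.3]{en}.

Let $v$ be as in Proposition \ref{lin}. Let $v_0$ solve $\partial_tv_0=\A_0v_0+F$ with $v_0(0)=0$. Then
$$ \partial_t\Pi(v-v_0)=\Pi\A\,\Pi(v-v_0)-2\Pi(Qv_0)_x. $$
The exponential decay and \eqref{parab} give $\|\Pi v\|_{L^2_tL^2_+}\lesssim\|F\|_{L^2_tH^{-1}_+}$. Next,
$$ \partial_t\Pi v=\A_0\Pi v+(\Pi\A-\A_0)\Pi v+\Pi F, $$
and $\Pi\A-\A_0$ is bounded from $L^2_+$ to $H^{-1}_+$. So \eqref{parab} gives the same bound for $\Pi v$ in $L^2_tH^1_+$. Finally,
$$ \|(1-\Pi)v\|_{H^1_+}\lesssim|\langle v,Q^2\rangle|+|\langle v,\nabla Q\rangle|. $$
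This proves Proposition \ref{lin}.

\end{document}
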